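\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathcal E}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\DD}{\mathcal D}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathsf P}
\newcommand{\en}{\mathfrak e}
\newcommand{\af}{\mathfrak a}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\s}{\sigma}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ang}[1]{\langle #1\rangle}

\begin{document}

\title[A universal blow-up law for wave maps]{A universal blow-up law for $(1+2)$-dimensional wave maps without symmetry}
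\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth wave map from $\R^{1+2}$ to $\Sp^2$ can become singular only by concentrating at least the energy $4\pi$ of the ground state. We study, with no symmetry assumption, the singularities that concentrate less than $4\pi+\eps_0$. We prove that either the gradient exceeds the self-similar rate by a fixed power of $T-t$ along a sequence of times, or the solution is asymptotic, in its rest frame, to one fixed harmonic map contracting at the scale
$2e^{-1}(T-t)e^{-\sqrt{|\log(T-t)|}}$.
Thus the law found by Rapha\"el, Rodnianski and Kim for a family of corotational solutions is the slowest one possible near the ground state, and a polynomial gap separates it from all others. The proof rests on a closed equation with memory for the dipole moment of the bubble, which we derive at the regularity of the energy.
\end{abstract}

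\maketitle

\section{Introduction}

This paper concerns singularities of energy critical wave maps
$$\Phi:\R^{1+2}\to\Sp^2\subset\R^3 .$$
The energy needed to form a singularity is well understood. By the threshold theorem of Sterbenz and Tataru \cite{ST1,ST2}, it is at least the energy $4\pi$ of the ground state harmonic map. Lawrie and Oh \cite{LO} used the topological degree to raise this to $8\pi$ for maps of degree zero. Both thresholds are sharp; see \cite{KST,RR,Col}.

Much less is known about how a singularity forms once the threshold is crossed. Rapha\"el and Rodnianski \cite{RR} constructed smooth corotational solutions that contract at the scale $(T-t)e^{-\sqrt{|\log(T-t)|}+O(1)}$, and Kim \cite{Kim} identified the constant for these solutions. We show that this law is forced, without any symmetry or preparation of the data. Here is a short form of the result; the full statement is Theorem~\ref{t:main}.

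\begin{thm}[Main theorem, simple version]\label{t:simple}
There are $\eps_0,\nu_0>0$ with the following property. Let $\Phi$ be a smooth wave map into $\Sp^2$ with energy less than $4\pi+\eps_0$ which blows up at time $T$, and suppose that
$\|\na_{t,x}\Phi(t)\|_{L^\infty}\lesssim (T-t)^{-1-\nu_0}$.
Then, in a suitable Lorentz frame and inside the light cone of the singular point, $\Phi$ is asymptotic in energy to a fixed ground state contracting at the scale
$$2e^{-1}(T-t)\,e^{-\sqrt{|\log(T-t)|}} .$$
\end{thm}

We now set up the problem. The wave map equation is
\begin{equation}\label{wm}
\p_t^2\Phi-\Delta\Phi=(|\na\Phi|^2-|\p_t\Phi|^2)\Phi .
\end{equation}
A solution is \emph{classical} if it is smooth and constant for large $|x|$. The energy density $\en=\frac12|\na_{t,x}\Phi|^2$ and the area density $q=\Phi\cdot(\p_1\Phi\times\p_2\Phi)$ satisfy
\begin{equation}\label{bog}
\en-q=\tfrac12\big(|\p_t\Phi|^2+|\psi|^2\big),\qquad \psi:=\p_1\Phi+\Phi\times\p_2\Phi ,
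\end{equation}
and $\int q=4\pi\deg\Phi$. We identify both $\R^2$ and $e_3^\perp\subset\R^3$ with $\C$, and write $z=x_1+ix_2$. The ground state is
$$Q(z)=\Sigma(1/z),\qquad \Sigma(w):=\frac{(2w,\,1-|w|^2)}{1+|w|^2}.$$
Every harmonic map of degree one is obtained from $Q$ by a translation, a dilation and a rotation of the target.

As in \cite{ST2}, we reverse time and place the singularity at the origin. So $\Phi$ is a smooth wave map on a cone
$$\mathcal C=\{0<t\le t_{\max},\ |x|\le t\},$$
lateral boundary included. Let $E(t)$ be its energy on the section $S_t=\{|x|\le t\}$. This function is nondecreasing, and $E_*=\lim_{t\to0}E(t)$ is the energy concentrated at the tip. The following result describes the solution when $E_*$ is close to $4\pi$.

\begin{thm}[Duyckaerts--Jia--Kenig--Merle]\label{t:djkm}{\rm\cite[Theorem 1.2]{DJKM}}
There is $\eps_0>0$ such that the following holds. Let $\Phi$ be a classical wave map with energy less than $4\pi+\eps_0$ which blows up at the origin as $t\to0$. Then there is a small velocity $\mathbf v$ such that $(\Phi,\p_t\Phi)(t)$ is the sum of a fixed pair in $\dot H^1\times L^2$, an error that tends to zero in $\dot H^1\times L^2$, and a harmonic map of degree $\pm1$, depending on $t$, Lorentz transformed with velocity $\mathbf v$ and concentrated within distance $o(t)$ of $\mathbf vt$.
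\end{thm}

This leaves the scale of the harmonic map undetermined. The authors of \cite{DJKM} also ask whether its axis stabilizes. We answer both questions for all singularities that are not polynomially faster than self-similar.

\begin{thm}[Universal blow-up law]\label{t:main}
There are absolute constants $\eps_0,\nu>0$ such that the following holds. Let $\Phi:\mathcal C\to\Sp^2$ be a smooth wave map with $0<E_*<4\pi+\eps_0$, and suppose that
\begin{equation}\label{H}
\iint_{\mathcal C\cap\{t\ge\tau\}}|\na_{t,x}\Phi|^4\,dx\,dt=O(\tau^{-1-\nu})\qquad\text{as }\tau\to0 .
\end{equation}
Then, after a Lorentz transformation fixing the origin, there is $O_*\in O(3)$ such that
\begin{equation}\label{concl}
\lim_{t\to0}\int_{S_t}\Big|\na\Big(\Phi(t,x)-O_*Q\Big(\frac{x}{\la_*(t)}\Big)\Big)\Big|^2+|\p_t\Phi|^2\,dx=0,
\end{equation}
where $\la_*(t)=2e^{-1}t\,e^{-\sqrt{|\log t|}}$.
\end{thm}

Condition \eqref{H} is Lorentz invariant. It holds if the norm of $\na_{t,x}\Phi(t)$ in $L^\infty(S_t)$ or in $\dot H^1(S_t)$ is $O(t^{-1-\nu/2})$. In particular Theorem~\ref{t:simple} follows. We also get a bound with no hypothesis on the rate.

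\begin{cor}[Sharp lower bound]\label{c:lower}
Every smooth wave map on $\mathcal C$ with $0<E_*<4\pi+\eps_0$ satisfies
$$\limsup_{t\to0}\ t\,e^{-\sqrt{|\log t|}}\,\|\na_{t,x}\Phi(t)\|_{L^\infty(S_t)}>0 .$$
\end{cor}

Indeed, if this failed, then \eqref{H} would hold and \eqref{concl} would give a contradiction.

The law has the following explanation. A bubble of size $\la$ has a tail of size $\la/|x|$, described by a dipole moment $a(t)\in\R^3$ with $|a|=\la$. This tail is not square integrable, so the inertia of the bubble depends on the waves it has already emitted. If no radiation falls onto the singularity, then $a$ solves, up to small errors,
\begin{equation}\label{heur}
\Big(\log\frac2{|a|}-\frac12\Big)a''+{\rm f.p.}\!\int_0^\infty a''(t+u)\frac{du}{u}
=\frac{(a\cdot a')a'}{|a|^2}-\frac{|a'|^2a}{2|a|^2}.
\end{equation}
For motion along a ray, with $|a|=te^{-L}$ and $s=|\log t|$, this reduces to $(L-1+\log2)\,dL/ds\approx\frac12$, which gives $\la_*$.

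The difficulty is that an arbitrary solution is not known to be in a perturbative regime. Its excess energy could be far larger than that of the moving bubble, and the bubble could almost collapse and re-expand many times. In Section~\ref{s:rad} we show that little radiation falls in and that a very small bubble cannot store excess energy. In Sections~\ref{s:dec} and~\ref{s:mod} we derive \eqref{heur} with errors measured only in terms of the excess energy. Section~\ref{s:proof} analyzes this equation and rules out near collapses.

\begin{rem}
Some condition such as \eqref{H} is necessary. There are smooth solutions with scale $t^k$ up to logarithms, $k\ge2$, due to Jeong \cite{Je}, and with scale $e^{-1/t}$, due to Colbrook \cite{Col}. Regularity also matters. The solutions of Krieger, Schlag and Tataru \cite{KST} and of Gao and Krieger \cite{GK} have scale $t^{1+\nu'}$ for any $\nu'>0$, but they are not smooth on the light cone. For small $\nu'$ they are stable under certain non-equivariant perturbations \cite{KMS}. See also \cite{JLR} for the relation between the rate and the radiation, and \cite{DKMM,JL,Gr} for decompositions at large energy.
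\end{rem}

\begin{rem}
The dichotomy is modeled on the log-log theory of Merle and Rapha\"el \cite{MR,Ra} for the mass critical Schr\"odinger equation. Modulation equations with memory were used by Pillai \cite{Pi} to construct corotational wave maps, and in \cite{BHK,DPW} for the harmonic map flow. Lemma~\ref{l:in} is a microlocal form of the channel of energy argument of \cite{DJKM}. The factorization of the linearized operator and the repulsivity of its partner, used in Lemma~\ref{l:lin}, go back to \cite{RS,RR} in the equivariant case. The conservation law \eqref{cons} was used by Shatah \cite{Sh}; see \cite{Gr} for compensation estimates based on it.
\end{rem}

\subsection{Faster singularities}
We do not classify the singularities that violate \eqref{H}, and our exponent $\nu$ is small. Section~\ref{s:conj} states what we expect in that regime.

\section{Reduction to the rest frame and modulation}\label{s:pre}

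Throughout, $C$ and $M$ are large absolute constants and $\kappa$ is a small positive one; they may change from line to line. Further small constants will be chosen so that $\nu\ll\nu_1\ll\eta'\ll\eta\ll\kappa$. We write $B_\rho=\{|x|<\rho\}$, and $\chi_0$ is a smooth radial cutoff equal to $1$ on $B_1$ and supported in $B_2$.

The first lemma is a version of the extension argument of \cite{ST2}.

\begin{lem}\label{l:ext}
Assume \eqref{H}. For each small $\tau$ there are $\tau'\in[\tau,2\tau]$ and a classical wave map on $(0,\tau']\times\R^2$, equal to $\Phi$ in $\mathcal C$, whose energy outside $S_t$ is $\lesssim E(2\tau)-E_*$ for all $t$. Its energy at time $\tau'$ in the shell $||x|-\tau'|\le w\le\tau$ is $O((w/\tau)^{1/2}\tau^{-\nu/2})$.
\end{lem}

\begin{proof}
The derivative $E'(t)$ is the integral of $\frac12|(\p_t+\p_r)\Phi|^2+\frac12|r^{-1}\p_\theta\Phi|^2$ over $\p S_t$. So we can choose $\tau'$ with
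$$\int_{\p S_{\tau'}}|\p_\theta\Phi|^2d\theta\lesssim E(2\tau)-E_*,\qquad \int_{S_{\tau'}}|\na_{t,x}\Phi|^4dx=O(\tau^{-2-\nu}).$$
The boundary values lie in a small cap. Extend them independently of $r$ up to $r=2\tau'$, interpolate to a constant on $2\tau'\le r\le3\tau'$, and take zero velocity. Smoothing in a thin layer outside $S_{\tau'}$ costs arbitrarily little energy. The bound on the shell follows from H\"older's inequality.

Now solve toward $t=0$. The exterior energy increases only by the flux $E(\tau')-E(t)$. It therefore stays small, while the solution inside the cone is smooth. By the local form of the small energy theorem (see \cite[Section 1.1]{ST2}), there is no singularity with $t>0$.
\end{proof}

Apply Theorem~\ref{t:djkm} to this extension. The energy, momentum and area on $S_t$ converge to those of a boosted ground state. These quantities are integrals of conserved currents whose flux through $\p\mathcal C$ is bounded by the energy flux. Hence their limits do not depend on how the cone is sliced. After a Lorentz transformation, and possibly a reflection of the target, we may thus assume that
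\begin{equation}\label{rest}
\E(t):=E(t)-4\pi\to0,\qquad \int_{S_t}q\,dx\to4\pi .
\end{equation}
By \eqref{bog}, the momentum on $S_t$ tends to zero.

For small $\bar t$ define
\begin{equation}\label{epsdef}
\tau=\bar t^{\,1/(1+20\nu)},\qquad \eps(\bar t)=\E(2\tau)^{1/2}.
\end{equation}
\emph{From now on we fix $\bar t$ and a small number $\eps\ge\eps(\bar t)$, put $L=|\log\eps|$, and replace $\Phi$ by its extension from Lemma~\ref{l:ext}.} It has degree one, energy $4\pi+O(\eps^2)$ and momentum $O(\eps^2)$.

We use the following rigidity estimate \cite{BMS,Top}. For every finite energy map $u:\R^2\to\Sp^2$ of degree one there is a harmonic map $\QQ$ of degree one with
\begin{equation}\label{rig}
\|\na(u-\QQ)\|_2^2\lesssim\|\na u\|_2^2-8\pi .
\end{equation}

\begin{lem}\label{l:mod}
For $0<t\le\tau$ we have
$$\Phi=\QQ+v,\qquad \QQ(t,x)=O(t)\,Q\Big(\frac{x-X(t)}{\la(t)}\Big),$$
with smooth parameters $(O,\la,X)\in SO(3)\times\R_+\times\R^2$ that do not depend on $\bar t$ or $\eps$. With $r=|x-X(t)|$,
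\begin{gather}
\|\p_t\Phi\|_2+\|\psi\|_2+\|\na v\|_2\lesssim\eps,\qquad
\|v\|_{L^2(r\le\rho)}^2\lesssim\eps^2\rho^2\log(2\rho/\la)\quad(\rho\ge\la),\label{vb}\\
|\la'|+|X'|+\la|O'|\lesssim\eps,\qquad \la+|X|\lesssim\eps t .\label{par}
\end{gather}
Moreover $\la(t)\ge t^{1+2\nu}$ and $\eps\ge\tau^{2\nu}$.
\end{lem}

\begin{proof}
Take $\QQ$ from \eqref{rig}. Since $\QQ\cdot v=-\frac12|v|^2$, we have
$$0\le\int|\na\Phi|^2-|\na\QQ|^2=\int|\na v|^2-|\na\QQ|^2|v|^2 .$$
So $\|v\|_{L^2(r\le\la)}\lesssim\eps\la$, and Poincar\'e's inequality on dyadic annuli gives \eqref{vb}. By the implicit function theorem we may change $\QQ$ by $O(\eps)$ so that
\begin{equation}\label{orth}
\int\chi_0(r/\la)\,v\cdot k\,dx=0
\end{equation}
for all $k$ tangent at $\QQ$ to the six-dimensional family of harmonic maps. This determines the parameters uniquely, and differentiating \eqref{orth} gives the first part of \eqref{par}.

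The energy of $\QQ$ outside $S_t$ is $O(\eps^2)$. Hence $|X|\le t$ and $\la\lesssim\eps t$, and then $|X|\lesssim\eps t$ by integration. Thus \eqref{orth} involves only the values of $\Phi$ in $\mathcal C$. Finally, a spacetime ball of radius $\la(t)$ about $(t,X(t))$ contributes $\gtrsim\la(t)^{-1}$ to \eqref{H}. So $\la(t)\ge c(\Phi)t^{1+\nu}$, and the last two assertions follow for small $\bar t$.
\end{proof}

Lemmas~\ref{l:ext} and~\ref{l:mod} give
\begin{equation}\label{shell}
\int_{||x|-\tau'|\le\bar t\eps^{-2}}\en(\tau',x)\,dx\le\eps^3 .
\end{equation}
We define the value of the bubble at infinity, its dipole moment, and its relative size by
$$p=Oe_3,\qquad a=\la Oe_1,\qquad b=\la/t .$$
Thus $|a|=\la$ and $|a'|\lesssim\eps$. Direct integration gives
\begin{equation}\label{mom}
\int|\na\QQ|^2\QQ=0,\qquad \int(x-X)\,|\na\QQ|^2\QQ=4\pi\,(a,\,-p\times a).
\end{equation}

Suppose $t_0,\ell\lesssim\bar t$ and $\la(t_0)\lesssim\eps\ell$. The coordinates in which $(t_0,X(t_0))$ is the origin and $\ell$ is the unit of length will be called a \emph{unit frame}. In a unit frame $\la(t)+|X(t)|\lesssim\eps\ang t$.

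We use two forms of the equation. The first is the conservation law
\begin{equation}\label{cons}
\p_tj_0=\operatorname{div}j,\qquad j_0=\Phi\times\p_t\Phi,\quad j=\Phi\times\na\Phi-\QQ\times\na\QQ=v\times\na\QQ+\Phi\times\na v ,
\end{equation}
where we subtracted the divergence free current of $\QQ$. For the second, note that $|\na\Phi|^2\Phi=|\psi|^2\Phi+2\p_1\Phi\times\p_2\Phi$ and $-\Delta\QQ=2\p_1\QQ\times\p_2\QQ$. The terms linear in $v$ form the divergence of a field $F_1$ with $|F_1|\lesssim|\QQ-p||\na v|$. Hence
\begin{equation}\label{flat}
\p_t^2\Phi-\Delta v=F_0+\operatorname{div}F_1,\qquad \|F_0\|_1\lesssim\eps^2,\quad \|F_1\|_{8/7}\lesssim\eps\la^{3/4}.
\end{equation}

\section{Absence of incoming radiation}\label{s:rad}

Since time has been reversed, radiation that falls onto the singularity moves \emph{away} from the bubble as $t$ increases. We show that \eqref{shell} leaves little of it.

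Let $P_k$ be the Littlewood--Paley projections. We need Tao's renormalization of small solutions \cite{Tao}; see \cite[Sections 2.2 and 3]{DJKM} for the form with small relative error used here.

\begin{thm}[Tao]\label{t:tao}
Classical data of small energy $O(\eps^2)$ give rise to a global classical wave map $\Psi$. There are numbers $c_k$ with $\sum c_k^2\lesssim\eps^2$, matrix fields $U_k$, and free waves $w_k$ such that, for all times,
\begin{gather*}
|U_k|+|U_k^{-1}|\lesssim1,\qquad |\na_{t,x}U_k|\lesssim\eps^{1/2}2^k,\\
\|\na_{t,x}P_k\Psi\|_2\lesssim c_k,\qquad \|\na_{t,x}(U_kP_k\Psi-w_k)\|_2\lesssim\eps^{1/2}c_k .
\end{gather*}
\end{thm}

Put $Z[f]=\p_tf-i|D|f$. For a free wave this evolves by $e^{-it|D|}$. Put also
$$Z=\p_t\Phi-i|D|v,\qquad\text{so that}\quad \|Z\|_2\lesssim\eps .$$
For a smooth function $m$ on the unit circle, let $m(D)$ have symbol $m(\xi/|\xi|)$, and set
$$\|g\|_{\Omega,m,\mu}^2=\sum_{2^k\ge\mu}\|m(D)P_kg\|_{L^2(\Omega)}^2 .$$
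The function $m(D)P_kZ[f]$ is a convolution of $\na_{t,x}f$ with a Schwartz kernel at scale $2^{-k}$. So, up to $O(\La^{-1}\|\na_{t,x}f\|_2)$, the quantity $\|Z[f]\|_{\Omega,m,\La/\ell}$ depends only on $\na_{t,x}f$ within distance $\ell$ of $\Omega$.

Let $m$ be supported in the interior of an arc $\Gamma$. Let $B=B(x_0,\ell)$ and $\s\ge\ell$, and let $\Omega$ be the $4\ell$-neighborhood of $x_0+\s\Gamma$. Then, uniformly in $\s$,
\begin{equation}\label{ker}
\|1_{\Omega^c}\,e^{-i\s|D|}m(D)P_k1_B\|_{L^2\to L^2}\lesssim_N(2^k\ell)^{-N}.
\end{equation}
On the part of $\Omega^c$ where $||x-x_0|-\s|\le3\ell$, non-stationary phase bounds the kernel by $2^{2k}(2^k\s)^{-N}$. For the remaining part, write the data, up to a negligible error, as $(2^{-2k}\Delta)^N$ applied to data supported in $B(x_0,2\ell)$. Then use that the fundamental solution vanishes outside the light cone and that its $n$th derivatives are $O(\s^{-1/2}u^{-n-1/2})$ at distance $u$ inside it.

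For $\Psi$ as in Theorem~\ref{t:tao} and a fattened projection $\tilde P_k$, the commutator estimate gives $m(D)\tilde P_kZ[w_k]=U_km(D)P_kZ[\Psi]+O_{L^2}(\eps^{1/2}c_k)$. The adjoint of \eqref{ker} therefore yields, for $\La\ge1$,
\begin{equation}\label{prop}
\|Z[\Psi](t)\|_{B,m,\La/\ell}\lesssim\|Z[\Psi](t+\s)\|_{\Omega,m,\La/\ell}+\eps(\eps^{1/2}+\La^{-1}).
\end{equation}

\begin{lem}\label{l:in}
Let $t,\rho\lesssim\bar t/\eps$ and $\la(t)\lesssim\eps\rho$. Let $n$ be a unit vector, $B=B(X(t)+\rho n,\rho/1000)$, and let $m$ be supported in $\{\omega\cdot n\ge-\frac14\}$. Then
$$\|Z(t)\|_{B,m,\La/\rho}\lesssim\eps(\eps^{1/2}+\La^{-1}).$$
\end{lem}

\begin{proof}
The energy of $\Phi(t)$ outside $B(X(t),\rho/200)$ is $O(\eps^2)$. Choose a good circle as in Lemma~\ref{l:ext} and fill it in. This gives classical data of energy $O(\eps^2)$ that agree with those of $\Phi$ outside $B(X(t),\rho/100)$. The resulting wave map $\Psi$ equals $\Phi$ at time $t+\s$ in the region $|x-X(t)|\ge\s+\rho/100$. At distance comparable to $\rho$ from the bubble, $\na\QQ$ is smooth at scale $\rho$ and has $L^2$ norm $O(\eps)$. So there we may interchange $Z$ and $Z[\Psi]$ at a cost $O(\eps/\La)$.

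Suppose first that $m$ is supported in $\{\omega\cdot n\ge\frac15\}$. Apply \eqref{prop} with $\Gamma=\{\omega\cdot n\ge\frac18\}$ and $\s=\tau'-t$. For $\omega\in\Gamma$ we have $|\rho n+\s\omega|\ge\s+\rho/8$. So a neighborhood of $\Omega$ lies where $\Psi=\Phi$, and also in the shell of \eqref{shell}. The claim follows in this case.

It remains to treat $m$ supported in a short arc in $\{|\omega\cdot n|\le\frac14\}$. Apply \eqref{prop} with $\s=\rho$. Now $|n+\omega|>1.2$, so again $\Psi=\Phi$ near $\Omega$. Also $\omega\cdot(n+\omega)/|n+\omega|>\frac12$, so the first case applies on $\Omega$ at time $t+\rho$.
\end{proof}

It follows that the low frequency part of $\Phi$ is the field radiated by the dipole. Set
$$R=\eps^{-1/10}.$$

\begin{lem}\label{l:dip}
In a unit frame, let $t'\in[0,1]$. Let $W$ be an $\R^3$-valued free wave whose data at time $t'$ are supported in $B_{100}$, are bounded by $1$ in $C^M$, and satisfy $\int\p_tW=0$. Then
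\begin{multline}\label{dip}
\int(\Phi\cdot\p_tW-\p_t\Phi\cdot W)(t')\,dx\\
=4\pi\int_{t'}^R\big(a\cdot\p_1W-(p\times a)\cdot\p_2W\big)(t,0)\,dt+O(\eps^{21/20}).
\end{multline}
\end{lem}

\begin{proof}
Let $\varpi(t)=\int\p_t\Phi\cdot W-\Phi\cdot\p_tW$. By \eqref{flat},
$$\varpi'=\int(|\na\QQ|^2\QQ+F_0)\cdot W-F_1\cdot\na W .$$
Expand $W$ to first order and use \eqref{mom}, recalling that $\la+|X|\lesssim\eps R$. This gives the main term of \eqref{dip}, with total error $O(\eps^2R^3L+\eps^{7/4}R^{7/4})$. It remains to bound $\varpi(R)$.

On $|x|\le R/2$ we have $|\p_tW(R)|\lesssim R^{-3}$. So replacing $\Phi(R)$ by $\Phi^\flat=\Phi-\chi_0(4x/R)(\QQ-p)$ changes $\varpi(R)$ by $O(\eps/R)$. The resulting pairing is
$$\operatorname{Re}\,\ang{\p_t\Phi-i|D|\Phi^\flat,\ f(R)},\qquad f=W+i|D|^{-1}\p_tW .$$
The first entry differs from $Z$ by a function of norm $O(\eps)$ that is smooth at scale $R$. The function $f$ evolves by $e^{-it|D|}$. At time $t'$ it has a bounded Fourier transform and decays like $\ang x^{-2}$, so
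$$f(t')=\sum_{2^k\ge R^{-1/2}}P_k\big(1_{B_{\sqrt R}}f(t')\big)+O_{L^2}(R^{-1/2}).$$
Split the directions into short arcs and use \eqref{ker} with $\ell$ a small multiple of $R$. Each piece of $f(R)$ is then located near $|x|=R$, with frequency close to the direction of $x$. Lemma~\ref{l:in} gives $|\varpi(R)|\lesssim\eps R^{-1/2}$.
\end{proof}

The next result will let us decrease $\eps$ whenever the bubble is much smaller than the excess energy allows.

\begin{prop}\label{p:en}
For each $\eta\in(0,\frac1{10})$ there is $\eta'\in(0,\eta)$ such that the following holds for small $\eps$. If $T_1\le\bar t$ and $\la(t)\lesssim\eps^{1+\eta}T_1$ for all $t\le T_1$, then
$$\E(\eps T_1)\le\eps^{2+2\eta'} .$$
\end{prop}

\begin{proof}
Rescale so that $T_1=\eps^{-\eta/2}$. Then $\la\lesssim\eps^{1+\eta/2}$ up to time $T_1$, and $\la\lesssim\eps t$ afterwards. We shall bound $\E(1)$, which suffices. Below, $t\le T_1/2$.

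\emph{Step 1: the energy flux has a sign.} In \eqref{dip} we have $|\na W(t,0)|\lesssim\ang{t-t'}^{-3}$. Taking data of the form $(\phi,0)$ and $(0,\p_i\phi)$, we obtain
\begin{equation}\label{low}
\|\na_{t,x}\Phi(t)\|_{H^{-M}(B_{20})}\lesssim\eps^{1+\eta/2}.
\end{equation}
Let $\phi$ be a cutoff to one of the balls $B$ of Lemma~\ref{l:in}, with $\frac12\le\rho\le11$, and put
$$Z_\phi=\phi\,\p_t\Phi-\frac D{|D|}\cdot(\phi\na\Phi).$$
Use \eqref{low} for frequencies below $\La$ and Lemma~\ref{l:in} for those above, where $\La$ is a small negative power of $\eps$. For some $\eta_1\in(0,\eta/4)$, this shows that the part of $Z_\phi$ with directions $\omega\cdot n\ge-\frac15$ has norm $O(\eps^{1+2\eta_1})$. The same bound holds for the divergence free part of $\phi\na\Phi$, since $\operatorname{curl}(\phi\na\Phi)=O_{L^2}(\eps)$. Plancherel's theorem gives, up to $O(\eps^{2+2\eta_1})$,
$$\|Z_\phi\|_2^2=2\int\phi^2\en,\qquad \Big\langle\frac{n\cdot D}{|D|}Z_\phi,Z_\phi\Big\rangle=-2\int\phi^2\,\p_t\Phi\cdot\p_n\Phi .$$
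Hence $\int\phi^2\p_t\Phi\cdot\p_r\Phi\ge\frac16\int\phi^2\en-C\eps^{2+2\eta_1}$.

Let $\chi$ be a nonincreasing radial cutoff, equal to $1$ on $B_1$, such that $\sqrt{-\chi'}$ is smooth and supported in $1\le|x|\le10$. The function $I_\chi(t)=\int\chi\en-4\pi$ is $O(\eps^2)$. A partition of unity gives
\begin{equation}\label{mono}
I_\chi'=-\int\chi'\,\p_t\Phi\cdot\p_r\Phi\ge\frac16\int|\chi'|\en-C\eps^{2+2\eta_1}.
\end{equation}
Integrating up to $T=\eps^{-\eta_1}$, we get
\begin{equation}\label{ann}
\frac1T\int_0^T\!\!\int_{2\le|x|\le9}\en\lesssim\eps^{2+\eta_1}.
\end{equation}
From now on $\chi=1$ on $B_3$ and $\chi$ is supported in $B_4$.

\emph{Step 2: kinetic energy.} The virial identity reads
$$\frac d{dt}\int\chi\,\p_t\Phi\cdot(x\cdot\na\Phi)=-\int\chi|\p_t\Phi|^2+O\Big(\int_{3\le|x|\le4}\en\Big).$$
Write $x=(x-X)+X$. We have $\|\chi|x-X|\na\Phi\|_2\lesssim\eps$. Also $\int\chi\,\p_t\Phi\cdot\na\Phi=O(\eps^2)$, because the total momentum and the energy outside $B_3$ are $O(\eps^2)$. So the differentiated quantity is $O(\eps^2)$, and
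\begin{equation}\label{kin}
\frac1T\int_0^T\!\!\int\chi|\p_t\Phi|^2\lesssim\eps^{2+\eta_1}.
\end{equation}

\emph{Step 3: potential energy.} We would like to test the equation against $v$, but $v$ need not be small in $L^\infty$. We test \eqref{cons} instead, using the paraproduct $\Pi(f,g)=\sum_kP_{<k-3}f\times P_kg$. Bernstein's inequality and almost orthogonality give
\begin{gather*}
\|\Pi(f,g)\|_2\lesssim\min\big(\|f\|_\infty\|g\|_2,\ \|f\|_2\|\na g\|_2\big),\\
\|y\times\na y-\Pi(y,\na y)\|_2\lesssim\|\na y\|_2^2 .
\end{gather*}
Define
$$\QQ^\flat=\chi_0(\eps^2r/\la)(\QQ-p),\qquad y=\Phi-\QQ^\flat,\qquad \zeta=\QQ^\flat\times(y-p)+\Pi(y,y).$$
Then $\na y=\na v+O_{L^2}(\eps^2)$. By \eqref{par}, $|\p_t\QQ^\flat|+|p'||\QQ^\flat|\lesssim\eps/(\la+r)$, and these functions vanish for $r\ge2\la/\eps^2$. Therefore
$$\|\p_t\zeta\|_2\lesssim\eps\sqrt L,\qquad \na\zeta=\Phi\times\na v-v\times\na\QQ+O_{L^2}(\eps^2).$$
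Since $\Phi\cdot\na v=-v\cdot\na\QQ$, it follows that
$$j\cdot\na\zeta=|\na v|^2-|\na\QQ|^2|v|^2+O_{L^1}(\eps^3).$$
An integration by parts and \eqref{vb} then give
$$\int\chi\,j\cdot\na\zeta=\int\chi\big(|\na\Phi|^2-|\na\QQ|^2\big)+O(\eps^{2+\eta/2}\sqrt L).$$

Let $\bar\zeta(t)$ be the mean of $\zeta$ on $B_4$, and let $\vartheta\ge0$ be a bump function adapted to $[T/2,T]$. Test \eqref{cons} against $\vartheta\chi(\zeta-\bar\zeta)$. The terms containing $j_0$ are bounded by \eqref{kin}, and the term containing $\na\chi$ by \eqref{ann}. We obtain
$$\frac1T\iint\vartheta\chi\big(|\na\Phi|^2-|\na\QQ|^2\big)\lesssim\eps^{2+\eta_1/2}\sqrt L .$$
With \eqref{kin}, this shows that $I_\chi(t')\lesssim\eps^{2+\eta_1/3}$ for some $t'\in[T/2,T]$. By \eqref{mono}, $\E(1)\le I_\chi(1)\le I_\chi(t')+C\eps^{2+\eta_1}$. We may take $\eta'=\eta_1/8$.
\end{proof}

\section{Local decay near the bubble}\label{s:dec}

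The harmonic map $\Sigma(z)$ is a rotation of $Q$. Represent a tangent field along it by the complex function $f$ for which the field equals $d\Sigma[\frac12(1+r^2)f]$, where $r=|z|$. The linearization of \eqref{wm} is then
\begin{equation}\label{lin}
\p_t^2f+\DD^*\DD f=0,\qquad \DD=2\bar\p+\frac{2z}{1+r^2},\qquad \bar\p=\tfrac12(\p_1+i\p_2).
\end{equation}
The tangent space $\mathcal T$ to the family of harmonic maps consists of the holomorphic polynomials of degree at most two divided by $1+r^2$.

\begin{lem}\label{l:lin}
Let $f$ solve \eqref{lin} with $\|\DD f\|_2^2+\|\p_tf\|_2^2\le1$. For $T,\rho\ge1$,
$$\Big(\frac1T\int_{-T}^T\|\DD f\|_{H^{-2}(B_\rho)}^2+\|\DD\p_tf\|_{H^{-2}(B_\rho)}^2dt\Big)^{1/2}\lesssim\rho^2T^{-1/16}.$$
\end{lem}

\begin{proof}
The function $g=\DD f$ solves $\p_t^2g+\DD\DD^*g=0$, and $\p_t^kg$ is bounded in $H^{-k}$ for $k\le2$. We may thus assume $\rho\le\rho_1:=T^{1/4}$. On the angular mode $e^{im\theta}$,
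$$\DD\DD^*=-\p_r^2-\frac1r\p_r+V_m,\qquad V_m=\frac{m^2}{r^2}+\frac{4(1-m)}{1+r^2}=\frac{(m-2)^2}{r^2}+\frac{4(m-1)}{r^2(1+r^2)}.$$
Use the first expression for $m\le1$ and the second for $m\ge2$. They show that $-rV_m'\gtrsim r^2(1+r^2)^{-3}$ uniformly in $m$.

Let $\tilde g$ be $g$ mollified in time at scale $1/\La$, with $\La=T^{1/8}$. It solves the same equation, with $\|\tilde g\|_2\le1$ and $\|\na_{t,x}\tilde g\|_2\lesssim\La$. Let $\mu(r)$ be nondecreasing, equal to $r$ for $r\le\rho_1$ and constant for $r\ge2\rho_1$, and put $\mu_1=\mu'+\mu/r$. On each mode,
$$-\frac d{dt}\operatorname{Re}\int\overline{\p_t\tilde g}\,\big(\mu\p_r\tilde g+\tfrac12\mu_1\tilde g\big)=\int\mu'|\p_r\tilde g|^2-\tfrac12\mu V_m'|\tilde g|^2-\tfrac14\Delta\mu_1|\tilde g|^2 .$$
Since $|\Delta\mu_1|\lesssim\rho_1^{-2}$, summing in $m$ and integrating in time gives
$$\frac1T\int_{-T}^T\|\tilde g\|_{L^2(B_\rho)}^2dt\lesssim\rho^4\big(\rho_1\La^2T^{-1}+\rho_1^{-2}\big)\lesssim\rho^4T^{-1/2}.$$
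Also $\|g-\tilde g\|_{H^{-1}}\lesssim\La^{-1}$. This proves the bound for $g$ with $T^{-1/8}$ in place of $T^{-1/16}$. Interpolation with the bound for $\p_t^2g$ gives the bound for $\p_tg$.
\end{proof}

Given $t$ and $\rho\ge1$, rescale and translate so that $\la(t)=1$ and $X(t)=0$. In these coordinates set
$$d_\rho(t)=\|v\|_{L^2(B_\rho)}+\|\p_tv\|_{H^{-2}(B_\rho)}+|p'|+|X'|+\sup_{|\s|\le\rho}|a'(t+\s)-a'(t)| .$$
The supremum is over those $\s$ for which $a(t+\s)$ is given by Lemma~\ref{l:mod}. Trivially $d_\rho\lesssim\rho^C\eps$. On average there is a power gain.

\begin{lem}\label{l:dec}
In a unit frame, $\|d_\rho\|_{L^2(0,1)}\lesssim\rho^C\eps^{1+\kappa}$.
\end{lem}

\begin{proof}
Let $T$ be a small negative power of $\eps$. By \eqref{par} and a covering argument, it suffices to bound the quadratic mean of $d_\rho$ on each window $|t-t_0|\le T\la(t_0)$. Normalize $t_0=0$ and $\QQ(0)=\Sigma(z)$. We may assume $\rho\le T^{\kappa}$. We write $\mathcal O$ for errors of size $O(\eps^2T^C)$, measured in $H^{-2}(B_T)$ in the case of functions, uniformly for $|t|\le2T$.

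The difference $u=\Phi-\QQ(0)$ is $O(\eps T^C)$ in $H^1\times L^2(B_{10T})$. Its normal component is $-\frac12|u|^2$. Its tangential part solves \eqref{lin} with a source $O(|u||\na u|+|\na_{t,x}u|^2)$, which is $O(\eps^2T^C)$ in $L^1\subset H^{-2}$.

Let $f$ solve \eqref{lin} with the tangential data of $u$, cut off at radius $4T$. By \eqref{vb}, $\|\DD f\|_2+\|\p_tf\|_2\lesssim\eps L$. Since $\DD^*\DD\ge0$, the flow of \eqref{lin} grows at most linearly on $H^{-1}\times H^{-2}$. Finite speed of propagation gives $u=f+\mathcal O$ and $\p_tu=\p_tf+\mathcal O$. Expanding $\QQ(t)$ to first order, we get
$$v=f-k_0+\mathcal O,\qquad \p_tv=\p_tf-k_1+\mathcal O,\qquad k_0(t),k_1(t)\in\mathcal T .$$

Let $y$ be $f-k_0$ or $\p_tf-k_1$, and let $8\rho\le\rho_1\le T$. Then $\|y\|_{H^{-2}(B_{\rho_1})}\lesssim\eps L\rho_1$. The function $(1+r^2)y$ has $\bar\p$-derivative $\frac12(1+r^2)\DD y$. Subtract from it the Cauchy transform of this derivative, cut off to $B_{\rho_1}$. What remains is holomorphic on $B_{\rho_1/2}$. By the mean value property it is bounded on $B_{\rho_1/4}$ by $C\eps L\rho_1^2+\rho_1^C\|\DD y\|_{H^{-2}(B_{\rho_1})}$. Its Taylor expansion to second order gives
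$$\operatorname{dist}_{H^{-2}(B_{2\rho})}(y,\mathcal T)\lesssim\rho^C\big(\eps L\rho_1^{-1}+\rho_1^C\|\DD y\|_{H^{-2}(B_{\rho_1})}\big).$$
By \eqref{orth} and its time derivative, $y$ satisfies the orthogonality conditions at $\QQ(0)$ up to $\mathcal O$. So $y$ itself obeys this bound, up to $\rho^C\mathcal O$. Apply Lemma~\ref{l:lin}, and take $\rho_1$ to be a small power of $T$. This bounds $v$ and $\p_tv$ in $H^{-2}(B_\rho)$. Interpolation with \eqref{vb} bounds $v$ in $L^2(B_\rho)$.

Next, test $\p_t\QQ=\p_t\Phi-\p_tv$ against $\rho^{-2}\chi_0(x/\rho)$. This gives
$$|p'|\lesssim\eps/\rho+\rho^C\|\p_tv\|_{H^{-2}(B_{2\rho})}.$$
Test it also against $\chi_0(x/\rho)\p_i\QQ$. By the momentum bound, $\int\p_t\Phi\cdot\p_i\QQ=O(\eps^2)$. Dilations and rotations about $p$ are orthogonal to $\p_i\QQ$ by parity. So $|X'|$ obeys the same bound as $|p'|$, up to a factor $\log(2\rho)$ and $\mathcal O$. Optimizing in $\rho$ bounds $p'$ and $X'$.

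Finally, by \eqref{orth}, $a'=\mathsf l(\p_tf)+\mathcal O$, where $\mathsf l$ is integration against fixed test functions. Since $\p_t\mathsf l(\p_tf)=-\mathsf l(\DD^*\DD f)$, Lemma~\ref{l:lin} bounds the last term of $d_\rho$.
\end{proof}

We also need to know that $a'$ does not oscillate on time scales between $\la$ and $1$. Let $\PP_\mu$, $\PP_{\le\La}$ and $\PP_{>\La}$ denote smooth projections to time frequencies of size $\mu$, at most $\La$, and more than $\La$.

\begin{lem}\label{l:osc}
In a unit frame, let $\Theta,\La\ge1$, and let $\phi\in C_c^\infty(0,1)$ be supported in $\{\la\ge\eps/\Theta\}$. Then
$$\|\PP_{>\La}(\phi a')\|_{L^2(\R)}\lesssim\big(\eps L\La^{-1/2}+(\La\Theta)^C\eps^{1+\kappa}\big)\|\phi\|_{C^1}.$$
\end{lem}

\begin{proof}
We may assume $\|\phi\|_{C^1}=1$ and $\La\le\eps^{-\kappa}$. The projection to frequencies above $1/(\La^2\eps)$ is an average of time differences. Shifts longer than $\La^3\eps$ contribute $O(\eps/\La)$. The other shifts are controlled by $d_{\La^3\Theta}$ and Lemma~\ref{l:dec}.

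Now let $\La\le\mu\le1/(\La^2\eps)$, so that $\la\mu\lesssim\La^{-2}$. By \eqref{flat},
$$(\p_t+i|D|)Z=i|D|\p_t\QQ+F_0+\operatorname{div}F_1 .$$
Since $-\Delta\QQ=|\na\QQ|^2\QQ$ has finite moments of order $7/4$, \eqref{mom} and \eqref{par} give
$$|\xi|\,\widehat{\p_t\QQ}(\xi)=-4\pi i\,e^{-i\xi\cdot X}\,\frac{\xi_1a'-\xi_2(p\times a)'}{|\xi|}+O\big(\eps(\la|\xi|)^{3/4}\big).$$
Split $\phi$ into $O(\mu/\La)$ pieces $\phi_i$ supported on intervals of length $\La/\mu$. On each of them $\xi\cdot X$ is constant up to $O(\eps\La)$ when $|\xi|\sim\mu$.

Multiply the equation for $\hat Z$ by $\phi_ie^{it|\xi|}$, integrate in $t$, and take the $L^2$ norm over $|\xi|\sim\mu$. The left side is $O(\eps)$. By Bernstein's inequality the errors contribute $O(\La(\eps^2+\eps(\la\mu)^{3/4}+\eps^2\La))=O(\eps)$. Therefore $\mu\|\PP_\mu(\phi_ia')\|_2^2\lesssim\eps^2$.

The functions $\PP_\mu(\phi_ia')$ have bounded overlap, up to rapidly decreasing tails. So $\|\PP_\mu(\phi a')\|_2\lesssim\eps\La^{-1/2}$. There are $O(L)$ dyadic values of $\mu$.
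\end{proof}

\section{The equation for the dipole moment}\label{s:mod}

For $h\in C_c^\infty(\R)$ put
$$\KK h(t)=\int_0^\infty h'''(t-u)\log u\,du .$$
This vanishes to the left of the support of $h$ and is $O(t^{-3})$ as $t\to\infty$. The following is the weak form of \eqref{heur}.

\begin{prop}\label{p:eq}
In a unit frame, let $\Theta\ge1$, and let $h\in C_c^\infty((0,1);\R^3)$ be supported in $\{\la\ge\eps/\Theta\}$. Then
\begin{multline}\label{eq}
\int\Big(\log\frac2\la-\frac12\Big)a'\cdot h'-\frac{|a'|^2\,a\cdot h}{2\la^2}\,dt-\int_0^Ra\cdot\KK h\,dt\\
=O\big(\Theta^C\eps^{1+\kappa}\|h\|_{C^M}\big).
\end{multline}
\end{prop}

\begin{proof}
Normalize $\|h\|_{C^M}=1$. We may assume $\Theta\le\eps^{-\kappa}$. Call a term \emph{negligible} if its time integral obeys the bound in \eqref{eq} for some $\kappa>0$.

Rotate the target so that $p=e_3$ at some time in the support of $h$. The mean of $\Phi$ over $B_1$ moves with speed $O(\eps)$. By \eqref{vb} it is within $O(\la+\eps|\log\la|^{1/2})$ of $p$. Hence
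\begin{equation}\label{axis}
|p-e_3|\lesssim\eps L\ \text{ on }\operatorname{supp}h,\qquad \la|p-e_3|\lesssim\eps^2R^2L\ \text{ on }[0,R].
\end{equation}
On the support of $h$, let $O_1(t)$ be the shortest rotation taking $e_3$ to $p$. Then
$$\QQ=O_1Q_\alpha(\cdot-X),\qquad Q_\alpha(z)=\Sigma(\alpha/z),\qquad a=O_1\alpha,\qquad \alpha\in\C .$$
We have $a-\alpha=O(\eps L\la)$ and $a'-\alpha'=O(d_1+\eps^2L)$. By Lemma~\ref{l:dec} we may interchange $a$ and $\alpha$ in the first integral of \eqref{eq}. Together with \eqref{axis}, this shows that the $e_3$ component of $h$ contributes a negligible amount. So assume that $h$ takes values in $\C$.

Let $r_1$ be a positive power of $\eps$ with small exponent. Put $\chi=\chi_0(r/r_1)$, and write $\operatorname{Av}g=-\int g(r)\chi'(r)\,dr$. Consider the Jacobi field
$$Y[h]=O_1\,\p_\alpha Q_\alpha[h](\cdot-X),\qquad |Y[h]|=\frac{2r|h|}{r^2+\la^2}.$$
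Testing \eqref{cons} against $\zeta=\chi\,\QQ\times Y[h]$ gives
\begin{equation}\label{test}
\iint j_0\cdot\p_t\zeta=\iint j\cdot\na\zeta .
\end{equation}

\emph{Step 1: the time derivative falls on $h$.} We have
$$j_0\cdot(\QQ\times Y[h'])=\p_t\Phi\cdot Y[h']+O\big(|v||\p_t\Phi|/(\la+r)\big),$$
and the error contributes $O(\eps^2L)$. Write $\p_t\Phi=\p_t\QQ+\p_tv$. After an integration by parts in time, the term with $\p_tv$ is $O(\Theta\eps Lr_1+\eps^2L^2)$ by \eqref{vb} and \eqref{par}.

In $\p_t\QQ$, the terms with $X'$ and $O_1'$ contribute $O(Ld_1)$. Here we use that $\int\chi Y[h']=O(\la L)$, because the leading term of $Y$ is odd. All these terms are negligible. What remains is
\begin{equation}\label{mass}
\alpha'\cdot h'\int\frac{4\chi r^2}{(r^2+\la^2)^2}dx=8\pi\Big(\operatorname{Av}\log r-\log\la-\frac12+O(\la^2/r_1^2)\Big)\alpha'\cdot h' .
\end{equation}

\emph{Step 2: the time derivative falls on the parameters.} The terms with $X'$ and $O_1'$ have $L^2$ norm $O(Ld_1/\la)$. Since $\|j_0\|_2\lesssim\eps\le\Theta\la$, they are negligible.

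The term with $\alpha'$ is $O(\eps(\la+r)^{-2})$. The region $r\ge\rho\la$ contributes $O(\Theta\eps/\rho)$. In the region $r\le2\rho\la$ we may replace $j_0$ by $\QQ\times Y[\alpha']$, with error $O(\Theta\rho^C(d_{2\rho}+\eps^2))$. Take $\rho$ to be a small negative power of $\eps$. Since $Y[\alpha']\times Y[h]$ is parallel to $\QQ$, we are left with
\begin{equation}\label{force}
\int\p_\alpha Q_\alpha[\alpha']\cdot\p_\alpha^2Q_\alpha[\alpha',h]\,dx=-8|\alpha'|^2\alpha\cdot h\int\frac{r^2\,dx}{(r^2+\la^2)^3}=-4\pi\frac{|\alpha'|^2\alpha\cdot h}{\la^2}.
\end{equation}

\emph{Step 3: the right side of \eqref{test}.} Write $j=(v\times\na\QQ+\QQ\times\na v)+v\times\na v$. Two integrations by parts show that the linear part contributes
$$-\int v\cdot(\Delta+|\na\QQ|^2)(\chi Y).$$
Now $(\Delta+|\na\QQ|^2)Y=-2(\na\QQ\cdot\na Y)\QQ$ and $v\cdot\QQ=-\frac12|v|^2$. So, apart from the commutator with $\chi$, all terms are quadratic in $v$. They are bounded by
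$$\eps\,\|(\la+r)^{-2}v\|_2\lesssim\Theta(d_\rho+\eps L/\rho),$$
which is negligible.

In the commutator term $r\sim r_1$. There we may replace $X$ by $0$ and $Y$ by $2h/z$, with negligible error. Thus the right side of \eqref{test} equals $-2\iint v\cdot G$ up to negligible terms, where
$$G=[\Delta,\chi]\frac hz=\Big(\chi''-\frac{\chi'}r\Big)\frac hz=-h\,\Delta\frac{1-\chi}z .$$
The function $G$ is orthogonal to constants and to $\alpha/z$. On its support, $\QQ=p+2\alpha/z+O(\eps^2L/r_1^2)$. So we may replace $v$ by $\Phi$.

\emph{Step 4: the memory term.} Let $W$ be the forward solution of $(\p_t^2-\Delta)W=G$. If the exponent defining $r_1$ is small enough, Duhamel's formula, Lemma~\ref{l:dip} and \eqref{axis} give
$$\iint\Phi\cdot G=8\pi\int_0^Ra\cdot\bar\p W(t,0)\,dt+O(\eps^{1+\kappa}).$$
We have $\bar\p G=-h\Delta g$ with $g=-\chi'/(2r)$. The free wave with data $(0,g)$ takes the value $\frac12\operatorname{Av}(u^2-r^2)_+^{-1/2}$ at the point $(u,0)$. Integrating by parts three times in $u$, we find
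$$\bar\p W(t,0)=-\frac12\operatorname{Av}\int_r^\infty h'''(t-u)\operatorname{arccosh}\frac ur\,du .$$
The difference between $1_{u>r}\operatorname{arccosh}(u/r)$ and $\log(2u/r)$ has $L^1$ norm $O(r)$, and it is $O(r^2/u^2)$ for $u\ge2r$. Hence, up to negligible terms, the right side of \eqref{test} is
$$8\pi\int_0^Ra\cdot\KK h\,dt-8\pi\big(\log2-\operatorname{Av}\log r\big)\int a'\cdot h'\,dt .$$
Comparison with \eqref{mass} and \eqref{force} gives \eqref{eq}.
\end{proof}

\section{Proof of the blow-up law}\label{s:proof}

\subsection{Local analysis of the equation}
Suppose $t_0,\ell\lesssim\bar t$ and
\begin{equation}\label{speed}
\eps^{1+2\eta}\lesssim\la(t_0)/\ell\lesssim\eps .
\end{equation}
We study
$$A(\s)=a(t_0+\ell\s)/\la(t_0),\qquad L_0=\log(\ell/\la(t_0)).$$
Bounded translations of $\s$, and bounded changes of the two normalizing factors, will be made freely. We have $|A'|\lesssim\eps^{-2\eta}$. For $\s\ge R$ this implies all the growth conditions imposed below. We may therefore regard $a$ as constant after time $\tau$.

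A bounded interval $J$ is \emph{$K$-regular} if $|A|\ge1/K$ on $J$ and $\|A\|_*\le K$, where
$$\|y\|_*=\sup_{\s\ge\inf J}\ang\s^{-3/2}|y(\s)| .$$
Let $\La=\eps^{-\theta}$, where $\theta\ll\kappa$ is an absolute constant, and let $\eta\ll\theta$. On a regular interval, Proposition~\ref{p:eq} and Lemma~\ref{l:osc} give
\begin{gather}
L_0A''+\MM A=\NN(A)+O_{H^{-M}_{\rm loc}}(\eps^{\kappa/2}),\label{ode}\\
\|\PP_{>\La}(\phi A')\|_2\lesssim\La^{-1/3}\quad(\phi\in C_c^\infty(J)),\qquad |A'|\lesssim\La^{1/100}.\label{hf}
\end{gather}
Here $\MM A={\rm f.p.}\int_0^\infty A''(\s+u)\,du/u$ is the adjoint of $\KK$ applied to $A$, and
$$\NN(A)=\big((\log|A|-c_0)A'\big)'-\frac{|A'|^2A}{2|A|^2},\qquad c_0=\log2-\tfrac12 .$$
Equation \eqref{eq} is covariant under scaling, and all losses are polynomial. So \eqref{ode} and \eqref{hf} remain true after any subinterval of $J$ of length at least $\eps^{3\eta}$ is rescaled to unit length. In every case $L/2\le L_0\le2L$.

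\begin{lem}\label{l:loc}
Let $J$ be $K$-regular and $J'\Subset J$, and let $\eps$ be small. The following hold with constants independent of $\eta$.
\begin{enumerate}
\item There is an affine function $\af$ with $\|A-\af\|_{H^1(J')}\lesssim1/L$.
\item Let $A_0$ be continuous and piecewise affine, with bounded slopes and at most one corner, which lies to the right of $J$. Suppose that $\|A-A_0\|_*\le\delta$, where $1/L\lesssim\delta\ll1$. Then
$$A=\text{\rm affine}+\frac g{L_0}+O_{H^1(J')}\Big(\frac\delta L\Big),\qquad g''=\NN(A_0)-\MM A_0 .$$
\item There is an affine function $\af$ with $\sup_J|A-\af|\lesssim\eta$. Here $J$ may be arbitrarily short.
\end{enumerate}
\end{lem}

\begin{proof}
Split the kernel $1/u$ as $e^{-u}/u+(1-e^{-u})/u$. The first part gives the multiplier $-\gamma_E-\log(1-\p_\s)$, with $\gamma_E$ Euler's constant. Its commutator with a cutoff has order $-1$. In the second part, integrate by parts twice. For $\phi\in C_c^\infty(J)$ we get
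\begin{equation}\label{sym}
\phi(L_0y''+\MM y)=\mathcal S(\phi y'')+O_{H^{-1}}(\|y\|_*),\qquad \mathcal S=L_0-\gamma_E-\log(1-\p_\s).
\end{equation}
On frequencies $O(\La)$, the symbol of $\mathcal S$ has real part at least $L/4$ and modulus $O(L)$. On those frequencies the error in \eqref{ode} is a positive power of $\eps$.

Apply \eqref{sym} to $A$, and pair with $\PP_{\le\La}^2(\phi A)$. Put $y=\PP_{\le\La}(\phi A)$. By \eqref{hf}, the nonlinear term contributes $O(\|y'\|_2^2+1)$. Hence
$$L\|y'\|_2^2\lesssim\|y'\|_2^2+L(\|y'\|_2+1).$$
So $A$ is bounded in $H^1_{\rm loc}(J)$, and $\NN(A)$ is bounded in $H^{-1}_{\rm loc}(J)$. Invert $\mathcal S$ on low frequencies and use \eqref{hf} on high ones. This gives $\|\phi A''\|_{H^{-1}}\lesssim1/L$, which is (1).

Under the hypothesis of (2), part (1) gives $A-A_0=O(\delta)$ in $H^1_{\rm loc}$. So $\NN(A)-\NN(A_0)=O(\delta)$ in $H^{-1}_{\rm loc}$. Cut $g$ off outside a neighborhood of $J'$, and put $y=A-A_0-g/L_0$. Then $\|y\|_*\lesssim\delta$, and $L_0y''+\MM y=O_{H^{-1}}(\delta)$ near $J'$, apart from the error in \eqref{ode}. Inverting $\mathcal S$ again proves (2).

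For (3), apply (1) to the Whitney intervals of $J$ of length at least $\eps^{3\eta}$. There are $O(\eta L)$ of them. The affine approximations on two consecutive intervals differ by $O(1/L)$ there, and hence also on the rest of $J$ up to the nearer endpoint. These differences sum to $O(\eta)$. On the remaining pieces of $J$, the function $A$ varies by $O(\eps^{\eta})$.
\end{proof}

Part (3) allows us to continue the solution.

\begin{cor}\label{c:cont}
Let $J_0\subset J$ be bounded intervals, and let $\af$ be affine with $2/K\le|\af|\le K/2$ on $J$, where $K\ge2$. Suppose that $J_0$ is $K$-regular and $|A-\af|\le\delta_1$ on $J_0$. If $\delta_1$ and $\eta$ are small in terms of $K$, $J_0$ and $J$, then $J$ is $K$-regular. In particular $J$ does not reach the time $t=0$.
\end{cor}

\begin{proof}
Consider the largest interval between $J_0$ and $J$ on which $|A-\af|\le1/K$. It is $K$-regular, so Lemma~\ref{l:loc}(3) gives $|A-\af|\lesssim\delta_1+\eta$ on it. Since $A$ is continuous and $a(0+)=0$, this interval is all of $J$.
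\end{proof}

Call a time $t_0$ \emph{$\delta$-linear} if
$$|a(\s t_0)-\s a(t_0)|\le\delta\la(t_0)\s^{3/2}\qquad\text{for }\s\ge\tfrac18 .$$
Below, $\delta$ is a small absolute constant, fixed before $\eta$.

\begin{lem}\label{l:peak}
There is $\gamma=\gamma(\delta)>0$ such that the following holds for small $\eta$ and $\eps$. If $t_0\le\bar t$, $b(t_0)\ge\eps^{1+\eta}$, and $b(t)\le b(t_0)\max(t/t_0,t_0/t)^\gamma$ for all $t\le\tau$, then $t_0$ is $\delta$-linear.
\end{lem}

\begin{proof}
Let $A(\s)=a(\s t_0)/\la(t_0)$. Let $J_0\ni1$ be the largest subinterval of $[\frac12,2]$ on which $|A|\ge\frac12$. By Lemma~\ref{l:loc}(3), $A$ is within $O(\eta)$ of an affine function $\af$ on $J_0$. Since $|\af|$ is convex and $|A(1)|=1$, the function $|A|$ cannot equal $\frac12$ at both ends. So $|J_0|\ge\frac12$, the slope of $\af$ is bounded, and $J_0$ contains a fixed neighborhood of $1$.

On this neighborhood $|\af(\s)|\le\s+O(\gamma+\eta)$, with equality up to $O(\eta)$ at $\s=1$. In the limit $\gamma+\eta\to0$ this forces $\af(\s)=\s A(1)$. Corollary~\ref{c:cont} and Lemma~\ref{l:loc}(3) now give the required bound on $[\frac18,\delta^{-4}]$. For larger $\s$ it follows from $|A|\le\s^{1+\gamma}$.
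\end{proof}

\subsection{Decay of the excess energy}
We now vary $\bar t$ and $\eps$. Put $\LL(s)=|\log\eps(e^{-s})|$. This function is nondecreasing and tends to infinity, and $\LL(s)\le2\nu s$ by Lemma~\ref{l:mod}.

\begin{lem}\label{l:sqrt}
There is $c>0$, independent of $\nu$, such that $\LL(s)\ge c\sqrt s$ for large $s$.
\end{lem}

\begin{proof}
Choose $C_0$ so that $b\le C_0\eps$ on $(0,\tau]$. We claim that
\begin{equation}\label{barrier}
b(t)\le\varphi(t):=C_0\eps\,(t/\bar t)^{1/(4L)}+\eps^{1+\eta}.
\end{equation}
Suppose not. Since $b(0+)=0$, the ratio $b/\varphi$ has a maximum greater than $1$ at some $t_0<\bar t$. By Lemma~\ref{l:peak}, $t_0$ is $\delta$-linear.

Apply Lemma~\ref{l:loc}(2) to $A(\s)=a(\s t_0)/\la(t_0)$ with $A_0=\s n$, where $n=A(1)$. Then $g''=n/(2\s)$. On $[\frac12,\frac32]$ we obtain
$$n\cdot A(\s)-\frac{\s\varphi(\s t_0)}{\varphi(t_0)}=\text{affine}+\Big(\frac1{2L_0}-\gamma'\Big)\s\log\s+O\Big(\frac\delta L\Big),$$
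where $0\le\gamma'\le1/(4L)$ and $L_0\le(1+\eta)L$. The left side has a maximum at $\s=1$. For small $\delta$ the right side has a positive second difference at the points $\frac12,1,\frac32$. This contradiction proves \eqref{barrier}.

By \eqref{barrier}, Proposition~\ref{p:en} applies with $T_1=\bar te^{-4\eta L^2}$. In view of \eqref{epsdef}, this gives, for large $L$,
$$\LL(s)\ge L\quad\Longrightarrow\quad\LL\big((1+20\nu)(s+L^2)\big)\ge(1+\eta')L .$$
Since $\nu\ll\eta'$, it follows that
$$\LL\big((1+\eta'/2)s\big)\ge(1+\eta')\min\big(\LL(s),\tfrac12\sqrt{\eta's}\big).$$
Iteration proves the lemma.
\end{proof}

Call $t_0$ \emph{good} if it is $\delta$-linear and $b(t_0)\ge\eps(t_0)^{1+\eta}$.

\begin{lem}\label{l:good}
There are arbitrarily small good times.
\end{lem}

\begin{proof}
Take $\eps=\eps(\bar t)$. Suppose that $b\le\eps^{1+\eta}$ on $(0,\eps\bar t]$ for every small $\bar t$. Then Proposition~\ref{p:en} gives $\LL((1+30\nu)s)\ge(1+\eta')\LL(s)$ for all large $s$. Since $\nu\ll\eta'$, this contradicts $\LL(s)\le2\nu s$.

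So there are arbitrarily small $\bar t$ and $t_1\le\eps\bar t$ with $b(t_1)>\eps^{1+\eta}$. Let $t_0$ maximize $b(t)\min(t/t_1,t_1/t)^\gamma$ on $(0,\tau]$. Then $b(t_0)\ge b(t_1)$. Also $(t_0/t_1)^\gamma\lesssim\eps^{-\eta}$, so $t_0\le\bar t$ if $\eta\ll\gamma$. Lemma~\ref{l:peak} shows that $t_0$ is good.
\end{proof}

\subsection{Exclusion of near collapses}
The next lemma is the main dynamical step. Its point is that a dipole which misses the origin cannot stop nearby. The memory term restores its speed, and it moves away for the rest of the available time.

\begin{lem}\label{l:key}
Let $t_0$ be a sufficiently small good time. Take $\bar t=t_0$ and $\eps=b(t_0)^{1/(1+\eta)}$. Then every
$$t\in[t_0^{1+\nu_1/7},\ t_0L^{-4}]$$
is $O(1/L)$-linear and satisfies $b(t)\ge\eps^{1+2\eta}$. Moreover, $t_0^{1+\nu_1/8}$ is good.
\end{lem}

\begin{proof}
Our choice of $\eps$ is allowed because $t_0$ is good. Let $s_0=|\log t_0|$ and $N=\lfloor\nu_1s_0\rfloor$. Since $b(t_0)\lesssim\eps(t_0)$, Lemma~\ref{l:sqrt} gives $L\ge\frac c2\sqrt{s_0}$. We can therefore choose $\nu_1$, independently of $\nu$, so that
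\begin{equation}\label{budget}
CN/L\le\eta'L/4 .
\end{equation}

\emph{Step 1: the approach.} We construct times $t_n$ and affine functions $\af_n$ with slopes $\beta_n$. Put $\ell_n=|a(t_n)|/|\beta_n|$. They will satisfy
$$|a-\af_n|\lesssim|a(t_n)|/L\qquad\text{on }|t-t_n|\le\tfrac34\ell_n .$$
For $n=0$ this follows from Lemma~\ref{l:loc}(1), and $\ell_0\sim t_0$.

As long as the angle between $a(t_n)$ and $\beta_n$ is at most $\pi/4$, set $t_{n+1}=t_n-\ell_n/2$. Corollary~\ref{c:cont} and Lemma~\ref{l:loc}(1) provide $\af_{n+1}$, with
$$|\beta_{n+1}-\beta_n|\lesssim|\beta_n|/L,\qquad \tfrac25\ell_n\le\ell_{n+1}\le\tfrac45\ell_n .$$
Suppose the construction has reached an index $m\le N$. Summing the differences of consecutive affine functions, and using that $t_0$ is $\delta$-linear, we get for $n\le m$
\begin{equation}\label{hist}
|a(t)-\af_n(t)|\lesssim\Big(\frac1L+\delta\Big(\frac{\ell_n}{\ell_0}\Big)^{1/4}\Big)|a(t_n)|\Big\langle\frac{t-t_n}{\ell_n}\Big\rangle^{3/2},\qquad t\ge t_m-\tfrac34\ell_m .
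\end{equation}
This supplies the growth bound needed for the next step, with an absolute constant $K$. By \eqref{budget},
\begin{equation}\label{slope}
|\beta_n|\ge b(t_0)\eps^{\eta'/3},
\end{equation}
so \eqref{speed} holds at every step.

\emph{Step 2: the construction cannot stop.} Suppose that the angle first exceeds $\pi/4$ at an index $m\le N$. It is then less than $\pi/2$. So the line $\af_m$ stays at distance at least $|a(t_m)|/2$ from the origin.

Put $t_*=t_m$ and $u_0=\ell_m/\delta$. By Corollary~\ref{c:cont} and Lemma~\ref{l:loc}(1), $t_*>10u_0$, and $a-\af_m=O_\delta(|a(t_*)|/L)$ on $|t-t_*|\le10u_0$. For $u$ of either sign define the slope
$$\beta(u)=\frac{a(t_*+2u)-a(t_*+u)}u .$$
We prove by induction over $u=2^ku_0$ that $t_*>3u$, that $a$ is within $O(|\beta(u)|u/L)$ of an affine function on $[t_*-3u,t_*-u/2]$, and that
\begin{equation}\label{ind}
|\beta(-u)-\beta(u)|\le|\beta(u)|/10 .
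\end{equation}
This holds for $u=u_0$. Assume it up to $u$, and use the variable $\s=(t-t_*)/u$.

By \eqref{hist} and the induction hypothesis, $a/u$ is within $O(\delta|\beta(u)|\ang\s^{3/2})$ of the broken line
$$A_0(\s)=\s\beta(u)\ \ (\s\ge0),\qquad A_0(\s)=\s\beta(-u)\ \ (\s\le0)$$
for $\s\ge-3$. By Corollary~\ref{c:cont}, the interval $[-8,-\frac14]$ is regular, with an absolute constant. In particular $t_*>8u$. By Lemma~\ref{l:loc}(1), the approximation by $A_0$ extends to $\s\ge-7$, and the assertion about affine approximation holds for $2u$.

We have $\NN(A_0)=A_0'/(2\s)$. The memory term $\MM A_0$ vanishes for $\s>0$ and equals $(\beta(u)-\beta(-u))/|\s|$ for $\s<0$. Apply Lemma~\ref{l:loc}(2) on each side of the corner. With $L_0=|\log|\beta(u)||$, we obtain
\begin{align*}
\beta(2u)-\beta(u)&=\frac{\log2}{L_0}\cdot\frac{\beta(u)}2+O\Big(\frac{\delta|\beta(u)|}L\Big),\\
\beta(-2u)-\beta(-u)&=\frac{\log2}{L_0}\Big(\beta(u)-\frac{\beta(-u)}2\Big)+O\Big(\frac{\delta|\beta(u)|}L\Big).
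\end{align*}
Up to these errors, the difference $\beta(-u)-\beta(u)$ is multiplied by $1-\log2/(2L_0)$, while $|\beta(u)|$ increases. For small $\delta$ this proves \eqref{ind} for $2u$.

The induction never ends, which contradicts $t_*>3u$. So the construction reaches the index $N$.

\emph{Step 3: conclusion.} By Lemma~\ref{l:mod},
$$t_N^{1+2\nu}\le\la(t_N)\le\ell_N\lesssim(4/5)^Nt_0 .$$
Since $\nu\ll\nu_1$, both $t_N$ and $\ell_N$ are at most $t_0^{1+\nu_1/6}$.

Given $t$ in the stated range, choose $n$ with $\ell_n\sim t$. Evaluating \eqref{hist} at $t_N$ shows that $\af_n(0)=O(|\beta_n|t/L)$. So \eqref{hist} says that $t$ is $O(1/L)$-linear. By \eqref{slope}, $b(t)\ge b(t_0)\eps^{\eta'/2}\ge\eps^{1+2\eta}$.

Finally, $\la\lesssim\la(t_0)$ on $[t_N,t_0]$ by Step 1. On $(0,t_N]$ we have $\la\le t_N\le\la(t_0)$. Proposition~\ref{p:en} with $T_1=t_0$ gives $\E(\eps t_0)\le\eps^{2+2\eta'}$. For $t=t_0^{1+\nu_1/8}$ it follows that $\eps(t)\le\eps^{1+\eta'}$. Hence $\eps(t)^{1+\eta}\le b(t_0)\eps^{\eta'}\le b(t)$, and $t$ is good.
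\end{proof}

\subsection{The sharp asymptotics}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Start from a good time given by Lemma~\ref{l:good} and iterate Lemma~\ref{l:key}. The resulting intervals overlap and cover all small times. From now on write
$$L=L(t)=|\log b(t)|,\qquad n(t)=a(t)/\la(t).$$
Every small $t$ is $O(1/L)$-linear, and \eqref{speed} holds with $\ell=t$ for an allowed value of $\eps$.

Let $A(\s)=a(\s t)/\la(t)$. By Lemma~\ref{l:loc}(2),
$$A(\s)=\s n+(1-\s)c(t)+\frac{\s\log\s}{2L}\,n+O_{H^1(1/4,4)}(L^{-2})$$
for some vector $c(t)=O(1/L)$. Comparing the expansions at $t$ and at $t/2$ gives $c(t)=\frac12c(t/2)+O(L^{-2})$. Since $L(t/2)=L(t)+O(1/L)$, iteration yields $c(t)=O(L^{-2})$. So, with $\mu=1/(2L)$,
\begin{equation}\label{power}
A(\s)=\s^{1+\mu}n+O(L^{-2})
\end{equation}
in $H^1(\frac14,4)$. Applying this on successive dyadic intervals shows that \eqref{power} also holds in the norm $\|\cdot\|_*$.

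Up to $O(\mu^2)$ we have
$$\MM\s^{1+\mu}=\frac{\mu\log\s}\s,\qquad \NN(\s^{1+\mu}n)=\frac n\s\Big(\frac12+(1-c_0)\mu+\frac32\mu\log\s\Big).$$
Fix $h\in C_c^\infty(\frac12,2)$, even as a function of $\log\s$, with $\int h\,d\s/\s=1$. Testing \eqref{ode} against $h$ gives
$$L\int A''h\,d\s=\Big(\frac12+(1-c_0)\mu\Big)n+O(L^{-2}).$$
Define the averaged velocity $\mathbf b(t)=\int a'(\s t)h(\s)\,d\s/\s$. Then $t\,\mathbf b'=b\int A''h\,d\s$, and \eqref{power} gives $\mathbf b=(1+\mu)bn+O(bL^{-2})$. Therefore
\begin{equation}\label{final}
t\,\mathbf b'=\Big(\frac1{2L}+\frac{1-\log2}{2L^2}\Big)\mathbf b+O\Big(\frac{|\mathbf b|}{L^3}\Big).
\end{equation}
Put $s=|\log t|$ and $\tilde L=-\log|\mathbf b|=L+O(1/L)$. Then \eqref{final} implies
$$\frac d{ds}\big(\tilde L-1+\log2\big)^2=1+O(\tilde L^{-2}).$$
Hence $\tilde L=\sqrt s+1-\log2+O(s^{-1/2}\log s)$. Equivalently,
$$\la(t)=\la_*(t)\big(1+O(s^{-1/2}\log s)\big).$$

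It remains to treat the other parameters. By \eqref{final}, the direction of $\mathbf b$ has $s$-derivative $O(s^{-3/2})$. So $n=Oe_1$ converges. By Lemma~\ref{l:dec} and \eqref{speed}, with $\eta\ll\kappa$,
$$\int_t^{2t}|p'|+\frac{|X'|}{\la}\,dt'\lesssim b(t)^{\kappa/2}.$$
Summing over dyadic times shows that $p=Oe_3$ converges and that $X(t)=o(\la(t))$. Thus $O(t)$ converges to a rotation $O_*$.

Finally, \eqref{vb} with $\bar t=t$ and $\eps=\eps(t)\to0$ gives \eqref{concl}. Undoing the possible reflection made in Section~\ref{s:pre} gives $O_*\in O(3)$.
\end{proof}

\section{A conjecture for faster singularities}\label{s:conj}

Condition \eqref{H} entered the proof only through the shell estimate \eqref{shell} and the lower bound $\la\ge t^{1+2\nu}$. Smooth radiation should add a bounded force to the right side of \eqref{heur}. Such a force competes with the other terms only when $\la$ is about $t^2$ or smaller. Together with the examples of \cite{Je,Col}, this suggests the following sharp form of the gap.

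\begin{conj}\label{conj}
Let $\Phi$ be a smooth wave map on $\mathcal C$ satisfying \eqref{rest}. Then $\log\la(t)/\log t$ converges as $t\to0$ to an element of $\{1,2,3,\dots\}\cup\{\infty\}$. If the limit is $1$, then \eqref{H} holds.
\end{conj}

We do not prove this. Without \eqref{H}, a deep near collapse could emit waves of very high frequency, and Theorem~\ref{t:tao} does not prevent a small fraction of them from returning to the tip much later. A version of \eqref{prop} whose error is localized in phase space would remove this obstacle. If Conjecture~\ref{conj} holds, then Theorem~\ref{t:main} describes every singularity near the ground state whose exponent is less than $2$.

\end{document}
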